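\documentclass[11pt,reqno]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{microtype}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathcal K}

\begin{document}

\title[Endpoint maximal estimates via single-frequency ones]
{Endpoint maximal estimates via single-frequency ones for dispersive equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a dispersive equation whose symbol is homogeneous of degree $m\ne1$ and has nonvanishing gradient. We prove that, for $p>2$, an $L^2\to L^p(\sigma)$ estimate that holds at each dyadic frequency implies the Sobolev estimate with the same exponent $p$ and the same regularity $s<n/2$. The measure $\sigma$ on spacetime is arbitrary, so the result applies to maximal functions, for which Littlewood--Paley theory is not available. It is false for $p=2$ and for the wave equation. We give two applications. First, together with a frequency localized theorem of An, Li and Wang, it shows that the global-in-time Schr\"odinger maximal operator maps $\dot H^{2/5}(\R^3)$ to $L^{30/11}(\R^3)$. This is the sharp three-dimensional counterpart of the $\dot H^{1/4}(\R)\to L^4(\R)$ inequality. Second, for the nonelliptic Schr\"odinger equation in every dimension, we determine all local and all scale-invariant $L^p$ maximal estimates with $2<p<\infty$, endpoints included.
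\end{abstract}

\maketitle

\section{Introduction}

Let $n\ge1$, and let $m>0$ with $m\ne1$. Throughout, $\Phi$ is a real function, smooth on $\R^n\setminus0$, such that
\begin{equation}\label{cond}
\nabla\Phi(\xi)\ne0\quad\text{and}\quad\Phi(\lambda\xi)=\lambda^m\Phi(\xi)
\qquad(\xi\ne0,\ \lambda>0).
\end{equation}
We write $u(t,x)=e^{it\Phi(D)}f(x)$ for the solution of
\[
i\partial_tu+\Phi(D)u=0,\qquad u(0,\cdot)=f .
\]
Let $\mathbb B^n$ be the unit ball. We denote by $M_{loc}(p;s)$ and $M_{glb}(p;s)$ the \emph{local-in-time} and \emph{global-in-time} maximal estimates
\[
\Big\|\sup_{0\le t\le1}|u|\Big\|_{L^p(\mathbb B^n)}\le C\|f\|_{H^s},
\qquad
\Big\|\sup_{t\in\R}|u|\Big\|_{L^p(\mathbb B^n)}\le C\|f\|_{H^s},
\]
and by $M_{inv}(p)$ the \emph{scale-invariant} estimate
\[
\Big\|\sup_{t\in\R}|u|\Big\|_{L^p(\R^n)}\le C\|f\|_{\dot H^{n/2-n/p}} .
\]
All three are understood for Schwartz functions $f$.

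Such estimates are usually proved one frequency at a time. Fix a real function $\varphi\in C_0^\infty$, supported in $\{1/2\le|\xi|\le2\}$, with $\sum_{k\in\Z}\varphi^2(2^{-k}\xi)=1$ for $\xi\ne0$. Put
\[
P_k=\varphi(2^{-k}D),\qquad U_kf(t,x)=e^{it\Phi(D)}P_kf(x),
\]
so that $u=\sum_kU_kP_kf$. Adding the pieces by the triangle inequality costs an arbitrarily small amount of regularity, or replaces $H^s$ by the Besov space $B^s_{2,1}$. We show that for $p>2$ this loss can always be avoided, whatever measure is used on spacetime.

\begin{thm}\label{thm:main}
Let $2\le q<p<\infty$ and $s<n/2$. Let $\sigma$ be any positive Borel measure on $\R\times\R^n$ and let $\K\subset\Z$. Suppose that
\begin{equation}\label{hyp}
\|U_kf\|_{L^p(\sigma)}\le A\,2^{ks}\|f\|_2
\qquad\text{for all }k\in\K\text{ and }f\in L^2(\R^n).
\end{equation}
Then, for all $f_k\in L^2(\R^n)$,
\begin{equation}\label{concl}
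\Big\|\sum_{k\in\K}|U_kf_k|\Big\|_{L^p(\sigma)}
\le CA\Big(\sum_{k\in\K}\big(2^{ks}\|f_k\|_2\big)^q\Big)^{1/q},
\end{equation}
where $C$ is independent of $\sigma$ and $\K$. In particular, if $\K=\Z$, then $\|u\|_{L^p(\sigma)}\le CA\|f\|_{\dot H^s}$.
\end{thm}

No curvature is required of $\Phi$, and no doubling or Muckenhoupt condition is required of $\sigma$. Taking $\sigma$ on a measurable graph gives the statement for maximal functions.

\begin{cor}\label{cor:max}
Let $2\le q<p<\infty$.
\begin{itemize}
\item[(i)] Let $s<n/2$ and $\K\subset\Z$, let $\mu$ be a Borel measure on $\R^n$, and let $I\subset\R$ be nonempty. If $\|\sup_{t\in I}|U_kf|\|_{L^p(\mu)}\le A2^{ks}\|f\|_2$ for all $k\in\K$ and $f\in L^2$, then
\[
\Big\|\sup_{t\in I}\sum_{k\in\K}|U_kf_k|\Big\|_{L^p(\mu)}
\le CA\Big(\sum_{k\in\K}\big(2^{ks}\|f_k\|_2\big)^q\Big)^{1/q}.
\]
\item[(ii)] The estimate $M_{inv}(p)$ is equivalent to
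\begin{equation}\label{unit}
\Big\|\sup_{t\in\R}|U_0f|\Big\|_{L^p(\R^n)}\le C\|f\|_2 .
\end{equation}
When it holds, it holds with $\dot B^{n/2-n/p}_{2,q}$ in place of $\dot H^{n/2-n/p}$.
\end{itemize}
\end{cor}

\begin{proof}
(i) The functions $U_kf_k$ are continuous. By monotone convergence we may therefore assume that $\K$ and $I$ are finite. Choose a Borel function $t(x)\in I$ at which the supremum in the conclusion is attained. The image $\sigma$ of $\mu$ under $x\mapsto(t(x),x)$ satisfies \eqref{hyp}, and \eqref{concl} is the desired inequality.

(ii) Clearly $M_{inv}(p)$ implies \eqref{unit}. Conversely, rescaling \eqref{unit} gives the hypothesis of (i) with $\mu=dx$, $I=\R$, $\K=\Z$ and $s=n/2-n/p$. Take $f_k=P_kf$.
\end{proof}

The same argument applies to maximal functions along curves, to nontangential maximal functions, and to the norms $L^p_tL^\infty_x$.

Maximal estimates for the Schr\"odinger equation go back to Carleson's question on pointwise convergence \cite{Car}. For $n=1$, the estimate $M_{inv}(4)$ is due to Kenig--Ruiz \cite{KR} and Kenig--Ponce--Vega \cite{KPV}. It is proved by summing the $TT^*$ kernels over all frequencies and applying the Hardy--Littlewood--Sobolev inequality. In higher dimensions the sharp estimates use cancellation that the size of the kernel does not detect. Du--Guth--Li \cite{DGL} and Du--Zhang \cite{DZ} proved $M_{loc}(2;s)$ for $s>n/(2(n+1))$, matching the example of Bourgain \cite{Bou}. J.~Lee \cite{Lee} obtained $M_{glb}(2;s)$ in the same range from a general local-to-global theorem. The Littlewood--Paley reduction \cite[Lemma 2.1]{Lee} is one of the steps that exclude the endpoint there.

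Two methods have been used to sum the frequencies without loss in this setting. The first is real interpolation. It needs single-frequency estimates at exponents on both sides of $p$, with different regularities. The second is the time tree in the recent proof, by OpenAI \cite{OA1,OA2}, of almost everywhere convergence at $s=n/(2(n+1))$. This is the closest earlier work. It starts from a local single-frequency weak $L^p$ bound for some $p>2$, and yields a local $L^1$ maximal estimate on the Sobolev space. Both methods need room below the available exponent. Neither reaches the smallest $p$ for which a scale-invariant estimate holds, whereas Theorem~\ref{thm:main} does.

Our first application is such a case. The estimates $M_{inv}(p)$ are the case $r=\infty$ of the problem, raised by Planchon \cite{Pla}, of bounding $u$ in $L^p_xL^r_t$; see Lee--Rogers--Vargas \cite{LRV} and Li--Miao--Yu \cite{LMY}. Du, Kim, Wang and Zhang \cite{DKWZ} showed that, for $\Phi(\xi)=|\xi|^2$, the estimate $M_{inv}(p)$ requires
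\begin{equation}\label{DKWZ}
p\ge\max_{1\le j\le n}\Big(2+\frac4{n-1+j+n/j}\Big).
\end{equation}
For $n=3$ the right side is $30/11$. An, Li and Wang \cite{ALW} have settled the three-dimensional problem for finite $r$. For $r=\infty$ they proved the sharp estimate for frequency localized data:
\begin{equation}\label{ALW}
\Big\|\sup_{t\in\R}|e^{it\Delta}f|\Big\|_{L^{30/11}(\R^3)}\le C\|f\|_2
\qquad\text{if }\operatorname{supp}\hat f\subset\{1/2\le|\xi|\le2\}.
\end{equation}
We remove the frequency localization, which completes the scale-invariant maximal problem in $\R^3$.

\begin{cor}\label{cor:3d}
Let $n=3$, $\Phi(\xi)=|\xi|^2$ and $2<p<\infty$. Then $M_{inv}(p)$ holds if and only if $p\ge30/11$. In particular,
\[
\Big\|\sup_{t\in\R}|e^{it\Delta}f|\Big\|_{L^{30/11}(\R^3)}\le C\|f\|_{\dot H^{2/5}(\R^3)} ,
\]
and the right side may be replaced by $C_q\|f\|_{\dot B^{2/5}_{2,q}}$ for any $q<30/11$.
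\end{cor}

\begin{proof}
Necessity is \eqref{DKWZ}. By \eqref{ALW} and the bound $\|U_0f\|_\infty\le C\|f\|_2$, the estimate \eqref{unit} holds for every $p\ge30/11$. Apply Corollary~\ref{cor:max}(ii).
\end{proof}

For $n=2$ and $n\ge4$, Corollary~\ref{cor:max} reduces the endpoint of \eqref{DKWZ} to the single-frequency estimate \eqref{unit}. We do not prove that estimate in those dimensions.

The second application uses only classical single-frequency estimates, and it holds in all dimensions.

\begin{cor}\label{cor:hyp}
Let $2<p<\infty$.
\begin{itemize}
\item[(i)] If the Hessian of $\Phi$ is nondegenerate on $\R^n\setminus0$, then $M_{inv}(p)$ holds for $p\ge2(n+2)/n$.
\item[(ii)] Let $n\ge2$, and let $\Phi$ be a nondegenerate indefinite quadratic form. Then $M_{inv}(p)$ holds if and only if $p\ge2(n+2)/n$. Each of $M_{loc}(p;s)$ and $M_{glb}(p;s)$ holds if and only if
\begin{equation}\label{range}
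s\ge\max\Big\{\frac n4-\frac{n-2}{2p},\ \frac n2-\frac np\Big\}.
\end{equation}
\end{itemize}
\end{cor}

For $n=2$, part (ii) is contained in the work of Kenig--Ponce--Vega \cite{KPV} and Rogers--Vargas--Vega \cite{RVV}. For $n\ge3$, the inequality $\dot H^{n/(n+2)}\to L^{2(n+2)/n}_xL^\infty_t$ appears to be new.

\begin{proof}
(i) Let $p\ge p_0:=2(n+2)/n$. The Stein--Tomas theorem \cite[Chapter IX]{Ste} bounds both $U_0f$ and $\partial_tU_0f$ in $L^p(\R^{1+n})$ by $C\|f\|_2$. Since
\[
\sup_t|U_0f|^p\le p\int_\R|U_0f|^{p-1}|\partial_tU_0f|\,dt,
\]
we get \eqref{unit}, and Corollary~\ref{cor:max}(ii) applies.

(ii) For $p\ge p_0$, the maximum in \eqref{range} is $n/2-n/p$, and all the positive assertions follow from (i).

Let $2<p<p_0$ and $k\ge0$. Split the support of $\varphi(2^{-k}\cdot)$ into boundedly many pieces, on each of which some $\partial_j\Phi$ has constant sign and size $\sim2^k$. Replace the variable $\xi_j$ by $\Phi(\xi)$ and use Plancherel's theorem. This gives the Kato smoothing bounds
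\[
\|U_kf\|_{L^2(\R\times\mathbb B^n)}\le C2^{-k/2}\|f\|_2,\qquad
\|\partial_tU_kf\|_{L^2(\R\times\mathbb B^n)}\le C2^{3k/2}\|f\|_2 .
\]
Hence $\|\sup_t|U_kf|\|_{L^2(\mathbb B^n)}\le C2^{k/2}\|f\|_2$. By (i), the $L^{p_0}$ norm of the same function is at most $C2^{kn/(n+2)}\|f\|_2$. H\"older's inequality now gives the hypothesis of Corollary~\ref{cor:max}(i), with $\mu$ the Lebesgue measure on $\mathbb B^n$, $I=\R$, $\K=\{k\ge0\}$ and $s=\frac n4-\frac{n-2}{2p}$. The frequencies $k<0$ contribute at most $C\|f\|_2$ pointwise. This proves $M_{glb}(p;s)$, and therefore $M_{loc}(p;s)$.

For necessity, $s\ge n/2-n/p$ is already forced at $t=0$. After a linear change of variables we have $\Phi(\xi)=\xi_1\xi_2+Q(\xi'')$, where $\xi''\in\R^{n-2}$ and $Q$ is a quadratic form. For large $\lambda$, let $0\le\hat f\le1$ be a smooth bump adapted to the box
\[
0\le\xi_1\le\lambda,\qquad|\xi_2-\lambda|\le1,\qquad|\xi''|\le\lambda^{1/2},
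\]
whose volume is $\sim\lambda^{n/2}$. Let $-c\le x_1\le0$, $|x_2|\le c$ and $|x''|\le c\lambda^{-1/2}$, and take $t=-x_1/\lambda$. On the box,
\[
x\cdot\xi+t\Phi(\xi)-\lambda x_2=(\xi_2-\lambda)(x_2+t\xi_1)+x''\cdot\xi''+tQ(\xi'')=O(c).
\]
For small $c$ we thus have $\sup_{0\le t\le1}|u|\gtrsim\lambda^{n/2}$ on a set of measure $\sim\lambda^{-(n-2)/2}$. Both $\|f\|_{H^s}$ and $\|f\|_{\dot H^s}$ are $\sim\lambda^{s+n/4}$. So $s\ge\frac n4-\frac{n-2}{2p}$ is necessary. For $s=n/2-n/p$ this condition is $p\ge p_0$.
\end{proof}

\begin{rem}
The restrictions in Theorem~\ref{thm:main} are needed, except possibly that $q=p$ might be allowed.
\begin{itemize}
\item[(a)] It fails for $p=q=2$. Let $n\ge2$, and let $\sigma$ be Lebesgue measure on $\{t=0,\ x_n=0\}$. Then \eqref{hyp} holds with $s=1/2$, but the trace theorem fails on $\dot H^{1/2}$.
\item[(b)] It fails for $m=1$. For the wave equation in the plane, the $L^4_tL^\infty_x$ Strichartz estimate holds at each dyadic frequency with $s=3/4$. Fang and Wang \cite{FW} showed that it fails on $\dot H^{3/4}$.
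\item[(c)] It fails for $s=n/2$, as a point mass shows. It fails for $q>p$, because $\dot B^{n/2-n/p}_{2,q}$ does not embed in $L^p$.
\end{itemize}
\end{rem}

We now describe the proof. Waves of frequency $2^k$ travel with speed about $2^{k(m-1)}$. Up to a harmless error, two points of spacetime therefore interact through only boundedly many frequencies. This alone is not enough, since the set of pairs interacting at a given frequency is not a product set. We cut spacetime at the quantiles of one function at a time. After $n+3$ rounds of cuts, the interacting frequency is a function of the first point plus a function of the second, and there Cauchy--Schwarz gains a power of the unknown constant $M$. The pairs that a cut fails to separate have small total weight because $p>2$. The outcome is an inequality $M\le CM^\theta$ with $\theta<1$. Cutting into sets of equal mass to exploit a gap between two exponents is an idea of Christ and Kiselev \cite{CK}. The time tree of \cite{OA1,OA2} also uses $p>2$ to sum powers of masses across frequencies.

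Section~\ref{sec:pre} contains the dual formulation and the bound for the error. In Section~\ref{sec:main} we deduce Theorem~\ref{thm:main} from two propositions and prove the first. The second is proved in Section~\ref{sec:add}.

\emph{Notation.} Points of $\R\times\R^n$ are written $z=(t,x)$ and $z'=(t',x')$. All sets and functions are Borel. Constants $C$, and those implicit in $\lesssim$, may depend on $n,\Phi,\varphi,p,q,s$, but never on $\sigma$ or $\K$.

\section{Preliminaries}\label{sec:pre}

\subsection{Reduction to a dual estimate}

By monotone convergence we may assume that $\K$ is finite and nonempty. Replacing $\sigma$ by $A^{-p}\sigma$, we may assume that $A=1$. Set
\[
r=q',\qquad b=r/p',\qquad\gamma=n/2-s .
\]
The hypotheses of Theorem~\ref{thm:main} become
\begin{equation}\label{exps}
p'<r\le2,\qquad b>1,\qquad\gamma>0 .
\end{equation}
Let $\delta_kz=(2^{km}t,2^kx)$. Let $\mathcal Q_k$ be the collection of preimages under $\delta_k$ of the half-open unit lattice cubes. Define
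\[
K(z)=\frac1{(2\pi)^n}\int e^{i(x\cdot\xi+t\Phi(\xi))}\varphi^2(\xi)\,d\xi .
\]

\begin{lem}\label{lem:box}
For $k\in\K$ and $Q\in\mathcal Q_k$ we have $\sigma(Q)\le C2^{-k\gamma p}$. In particular, $\sigma$ is finite on compact sets.
\end{lem}

\begin{proof}
Given $z_0=(t_0,x_0)$, let $\hat f(\xi)=e^{-i(x_0\cdot\xi+t_0\Phi(\xi))}\varphi(2^{-k}\xi)$. Then $\|f\|_2\sim2^{kn/2}$ and $U_kf(z)=2^{kn}K(\delta_k(z-z_0))$. The function $K$ is continuous and $K(0)>0$, so $|U_kf|\gtrsim2^{kn}$ on the set where $|\delta_k(z-z_0)|\le c$. By \eqref{hyp}, this set has measure at most $C2^{-k\gamma p}$. Boundedly many such sets cover $Q$.
\end{proof}

Put $T_k=2^{-ks}U_k$, regarded as an operator from $L^2(\R^n)$ to $L^p(\sigma)$. By \eqref{hyp},
\begin{equation}\label{single}
\|T_k^*h\|_2\le\|h\|_{L^{p'}(\sigma)}\qquad(k\in\K).
\end{equation}
Call $g$ a \emph{test function} if it is nonnegative, bounded and compactly supported.

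Given the functions $f_k$, choose unimodular functions $e_k$ with $|U_kf_k|=\overline{e_k}\,U_kf_k$. For every test function $g$,
\begin{align*}
\int\sum_{k\in\K}|U_kf_k|\,g\,d\sigma
&=\sum_{k\in\K}2^{ks}\langle f_k,T_k^*(e_kg)\rangle\\
&\le\Big(\sum_{k\in\K}\big(2^{ks}\|f_k\|_2\big)^q\Big)^{1/q}
\Big(\sum_{k\in\K}\|T_k^*(e_kg)\|_2^r\Big)^{1/r}.
\end{align*}
Keep the $e_k$ fixed from now on. Let $M$ be the least number $\ge1$ such that
\begin{equation}\label{defM}
\sum_{k\in\K}\|T_k^*(e_kg)\|_2^r\le M\|g\|_{L^{p'}(\sigma)}^r
\qquad\text{for all test functions }g .
\end{equation}
By \eqref{single}, $M\le\#\K<\infty$. By duality, Theorem~\ref{thm:main} follows once we show that $M\le C$.

\subsection{The kernel away from the cones}

For bounded compactly supported $h$ and $h'$, homogeneity gives
\begin{equation}\label{TT}
\langle T_k^*h,T_k^*h'\rangle
=2^{2k\gamma}\iint K(\delta_k(z'-z))\,h(z)\overline{h'(z')}\,d\sigma(z)\,d\sigma(z').
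\end{equation}
By \eqref{cond}, there is $C_1$ such that $2/C_1\le|\nabla\Phi|\le C_1/2$ on the support of $\varphi$. Define the cones
\[
\Gamma_k=\big\{(t,x):\ C_1^{-1}2^{k(m-1)}|t|<|x|<C_1\,2^{k(m-1)}|t|\big\}.
\]
They are symmetric about the origin, and $t\ne0$ and $x\ne0$ on them. If $z\notin\Gamma_0$, then $|x+t\nabla\Phi(\xi)|\gtrsim|z|$ on the support of $\varphi$. Integration by parts in $\xi$, followed by rescaling, gives
\begin{equation}\label{off}
|K(\delta_kz)|\le C(1+|\delta_kz|)^{-n-2}\qquad(z\notin\Gamma_k).
\end{equation}
For a test function $g$, put
\[
R_k(g)=2^{2k\gamma}\iint(1+|\delta_k(z'-z)|)^{-n-2}g(z)g(z')\,d\sigma(z)\,d\sigma(z').
\]
The following lemma is a variant of the trace inequality of Adams \cite{Ada}.

\begin{lem}\label{lem:rest}
If $\|g\|_{L^{p'}(\sigma)}\le1$, then $\sum_{k\in\K}R_k(g)^{r/2}\le C$.
\end{lem}

\begin{proof}
Let $D_k(g)=\big(\sum_{Q\in\mathcal Q_k}(\int_Qg\,d\sigma)^r\big)^{1/r}$. The weight $(1+|\cdot|)^{-n-2}$ is summable on $\Z^{1+n}$, and $r\le2$. Hence
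\[
R_k(g)\lesssim2^{2k\gamma}\sum_{Q\in\mathcal Q_k}\Big(\int_Qg\,d\sigma\Big)^2
\le\big(2^{k\gamma}D_k(g)\big)^2 .
\]
The functional $D_k$ is subadditive and $D_k(g)\le\int g\,d\sigma$. By H\"older's inequality and Lemma~\ref{lem:box}, we also have $D_k(g)^r\lesssim2^{-k\gamma p(r-1)}\int g^r\,d\sigma$.

Split $g$ at the height $h_k=2^{k\gamma p/p'}$, for which $2^{k\gamma}=h_k^{p'-1}$ and $2^{k\gamma p}=h_k^{p'}$. Use the first bound on the part where $g>h_k$, and the second on the rest. This gives
\[
\big(2^{k\gamma}D_k(g)\big)^r\lesssim
\Big(h_k^{p'-1}\int_{g>h_k}g\,d\sigma\Big)^r+h_k^{p'-r}\int_{g\le h_k}g^r\,d\sigma .
\]
By \eqref{exps}, $(h_k)$ is a geometric sequence with ratio greater than one, and $p'-1>0>p'-r$. Summing under the integral sign,
\[
\sum_kh_k^{p'-1}\int_{g>h_k}g\,d\sigma+\sum_kh_k^{p'-r}\int_{g\le h_k}g^r\,d\sigma
\lesssim\int g^{p'}d\sigma\le1 .
\]
Since $r\ge1$, the lemma follows.
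\end{proof}

\section{From one frequency to all frequencies}\label{sec:main}

Fix a test function $g$ with $\|g\|_{L^{p'}(\sigma)}=1$, and let $\nu$ be the probability measure $g^{p'}d\sigma$. For $E\subset\R\times\R^n$, put
\[
v_k(E)=T_k^*(e_kg\chi_E).
\]
Applying \eqref{single} and \eqref{defM} to $g\chi_E$, we obtain
\begin{equation}\label{two}
\|v_k(E)\|_2^r\le\nu(E)^b\quad(k\in\K),
\qquad
\sum_{k\in\K}\|v_k(E)\|_2^r\le M\nu(E)^b .
\end{equation}
For two sets $E$ and $F$, define
\[
B(E,F)=\sum_{k\in\K}|\langle v_k(E),v_k(F)\rangle|^{r/2}.
\]
Since $r/2\le1$, $B$ is subadditive in each argument under finite disjoint unions. By Cauchy--Schwarz and \eqref{two},
\begin{equation}\label{triv}
B(E,F)\le M\big(\nu(E)\nu(F)\big)^{b/2}.
\end{equation}
Theorem~\ref{thm:main} is a consequence of the following estimate.

\begin{thm}\label{thm:boot}
There is $\theta\in(0,1)$, depending only on $n$ and $b$, such that $B(E,F)\le CM^\theta$ for all $E$ and $F$.
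\end{thm}

Indeed, when $E=F=\R\times\R^n$, the quantity $B(E,F)$ is the left side of \eqref{defM}. Taking the supremum over $g$ gives $M\le CM^\theta$. As $M$ is finite, $M\le C$.

\subsection{Reduction to ordered pairs}

\begin{defn}
Let $\phi$ be a real function on $\R\times\R^n$. A pair $(E,F)$ is \emph{ordered by $\phi$} if there is $c\in\R$ such that $\phi\le c$ on one of the two sets and $\phi\ge c$ on the other. A \emph{subpair} of $(E,F)$ is a pair $(E',F')$ with $E'\subset E$ and $F'\subset F$.
\end{defn}

A subpair of an ordered pair is again ordered.

\begin{prop}\label{prop:order}
Let $0<\theta<1$ and $L\ge1$. Suppose that $B(E',F')\le LM^\theta$ for every subpair $(E',F')$ of $(E,F)$ that is ordered by $\phi$. Then
\[
B(E,F)\le17LM^{\theta'},\qquad
\theta'=\max\Big\{\frac{1+\theta}2,\ 1-\frac{(b-1)(1-\theta)}4\Big\}<1 .
\]
\end{prop}

\begin{proof}
Let $N\ge1$ be an integer. For $1\le i<N$, let
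\[
c_i=\min\{c\in\R:\ \nu(\phi\le c)\ge i/N\}.
\]
The complement of these points in $\R$ consists of at most $N$ open intervals $J$, and each satisfies $\nu(\phi\in J)\le1/N$. These intervals and the distinct points $c_i$ form a partition $\mathcal J$ of $\R$ with at most $2N$ members. For $J\in\mathcal J$, write $E_J=E\cap\{\phi\in J\}$ and $F_J=F\cap\{\phi\in J\}$. Then
\[
B(E,F)\le\sum_{J,J'\in\mathcal J}B(E_J,F_{J'}).
\]
The pair $(E_J,F_{J'})$ is ordered by $\phi$ if $J\ne J'$, and also if $J=J'$ is a single point. At most $N$ terms remain, and by \eqref{triv} each of them is at most $MN^{-b}$. Thus
\[
B(E,F)\le4N^2LM^\theta+N^{1-b}M .
\]
Choose $N$ with $M^{(1-\theta)/4}\le N\le2M^{(1-\theta)/4}$.
\end{proof}

\subsection{From ordered pairs to additive pairs}

\begin{defn}
A pair $(E,F)$ is \emph{$C_0$-additive} if there are functions $\alpha:E\to\Z$ and $\beta:F\to\Z$ such that
\[
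|k-\alpha(z)-\beta(z')|\le C_0
\qquad\text{whenever }z\in E,\ z'\in F,\ z'-z\in\Gamma_k .
\]
\end{defn}

\begin{prop}\label{prop:add}
If $(E,F)$ is $C_0$-additive, then
\[
B(E,F)\le C(C_0)\,M^{\theta_0},\qquad
\theta_0=\max\Big\{\frac34,\ 1-\frac{b-1}8\Big\}<1 .
\]
\end{prop}

We postpone the proof to Section~\ref{sec:add}, and first combine the two propositions.

\begin{proof}[Proof of Theorem~\ref{thm:boot}]
Suppose first that $(E,F)$ is ordered by each of the $n+1$ coordinate functions $t,x_1,\dots,x_n$. Let $t^0,x_1^0,\dots,x_n^0$ be the corresponding constants, and put
\[
\tau(z)=|t-t^0|,\qquad\ell(z)=\sum_{i=1}^n|x_i-x_i^0| .
\]
For $z\in E$ and $z'\in F$, each of these constants lies between the corresponding coordinates of $z$ and $z'$. Therefore
\begin{equation}\label{split}
|t'-t|=\tau(z)+\tau(z'),\qquad
\sum_{i=1}^n|x_i'-x_i|=\ell(z)+\ell(z').
\end{equation}

Let $(E',F')$ be a subpair of $(E,F)$ that is ordered by both $\tau$ and $\ell$. We claim that it is $C_0$-additive, with $C_0$ depending only on $n$ and $\Phi$. On $E'\times F'$, the function $\tau_*=\max\{\tau(z),\tau(z')\}$ is either identically $\tau(z)$ or identically $\tau(z')$. The same is true of $\ell_*=\max\{\ell(z),\ell(z')\}$. By \eqref{split}, we have $|t'-t|\sim\tau_*$ and $|x'-x|\sim\ell_*$. If $z'-z\in\Gamma_k$, then $\tau_*$ and $\ell_*$ are positive and $\ell_*\sim2^{k(m-1)}\tau_*$. Since $m\ne1$, this means that
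\[
k=\frac{\log_2\ell_*}{m-1}-\frac{\log_2\tau_*}{m-1}+O(1).
\]
Each of the two fractions depends on only one of the points $z,z'$. Round each to an integer, and give it the value $0$ where the argument of its logarithm vanishes. Collecting the terms that depend on $z$ into $\alpha$, and those that depend on $z'$ into $\beta$, proves the claim.

By Proposition~\ref{prop:add}, $B(E',F')\le CM^{\theta_0}$ for every such subpair. Proposition~\ref{prop:order} with $\phi=\ell$ gives $B\le CM^{\theta_1}$ for every subpair of $(E,F)$ that is ordered by $\tau$. A second application, with $\phi=\tau$, gives $B(E,F)\le CM^{\theta_2}$. Here $\theta_1,\theta_2<1$ depend only on $b$.

We have shown that $B\le CM^{\theta_2}$ for all pairs ordered by all $n+1$ coordinates. Suppose that a bound $B\le CM^\theta$ with $\theta<1$ holds for all pairs ordered by the first $j$ coordinates. Then Proposition~\ref{prop:order}, with $\phi$ the $j$-th coordinate, gives a bound $B\le CM^{\theta'}$ with $\theta'<1$ for all pairs ordered by the first $j-1$ coordinates. After $n+1$ such steps no ordering condition is left, and the theorem is proved.
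\end{proof}

\section{Proof of Proposition~\ref{prop:add}}\label{sec:add}

In this section constants may also depend on $C_0$. For $i,j\in\Z$, put
\[
E_i=\{z\in E:\alpha(z)=i\},\qquad F_j=\{z'\in F:\beta(z')=j\},
\]
and, for $k\in\K$,
\[
a_{ik}=\|v_k(E_i)\|_2^r,\qquad a'_{jk}=\|v_k(F_j)\|_2^r .
\]

\subsection{Removing the interactions off the cones}

Since $K$ is bounded and $g\in L^1(\sigma)$, formula \eqref{TT} gives the absolutely convergent expansion
\[
\langle v_k(E),v_k(F)\rangle=\sum_{i,j}\langle v_k(E_i),v_k(F_j)\rangle .
\]
If $|k-i-j|>C_0$, then $z'-z\notin\Gamma_k$ for all $z\in E_i$ and $z'\in F_j$. By \eqref{off}, the sum of the absolute values of all such terms is at most $CR_k(g)$.

Let $\Lambda$ be the set of triples $(i,j,k)\in\Z\times\Z\times\K$ with $|k-i-j|\le C_0$. Using $r/2\le1$ and Lemma~\ref{lem:rest}, we obtain
\begin{equation}\label{toep}
B(E,F)\le C+\sum_{(i,j,k)\in\Lambda}(a_{ik}a'_{jk})^{1/2}.
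\end{equation}
Any two indices of a triple in $\Lambda$ determine the third up to $O(1)$ choices.

\subsection{Heavy and light sets}

Let $0<\epsilon\le1$. Call $i$ \emph{heavy} if $\nu(E_i)>\epsilon$, and \emph{light} otherwise. There are at most $1/\epsilon$ heavy indices.

Fix a heavy $i$. In the triples $(i,j,k)\in\Lambda$, each $j$ occurs with $O(1)$ values of $k$, and each $k$ occurs with $O(1)$ values of $j$. We apply Cauchy--Schwarz, and then use the second bound in \eqref{two} for $E_i$ and the first bound for the sets $F_j$:
\begin{align*}
\sum_{(j,k):\,(i,j,k)\in\Lambda}(a_{ik}a'_{jk})^{1/2}
&\lesssim\Big(\sum_ka_{ik}\Big)^{1/2}\Big(\sum_j\max_ka'_{jk}\Big)^{1/2}\\
&\le M^{1/2}\Big(\sum_j\nu(F_j)^b\Big)^{1/2}\le M^{1/2}.
\end{align*}
The last step holds because the $F_j$ are disjoint and $b>1$. So the heavy indices contribute at most $C\epsilon^{-1}M^{1/2}$ to \eqref{toep}.

For the light indices we apply Cauchy--Schwarz in all three variables, and use the second bound in \eqref{two} for both families of sets:
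\begin{align*}
\sum_{\substack{(i,j,k)\in\Lambda\\ i\text{ light}}}(a_{ik}a'_{jk})^{1/2}
&\lesssim\Big(\sum_{i\text{ light}}\sum_ka_{ik}\Big)^{1/2}
\Big(\sum_j\sum_ka'_{jk}\Big)^{1/2}\\
&\le M\Big(\sum_{i\text{ light}}\nu(E_i)^b\Big)^{1/2}
\Big(\sum_j\nu(F_j)^b\Big)^{1/2}
\le\epsilon^{(b-1)/2}M .
\end{align*}
Inserting both bounds in \eqref{toep}, we find
\[
B(E,F)\lesssim1+\epsilon^{-1}M^{1/2}+\epsilon^{(b-1)/2}M .
\]
The choice $\epsilon=M^{-1/4}$ gives $B(E,F)\lesssim M^{\theta_0}$. This proves Proposition~\ref{prop:add}, and completes the proof of Theorem~\ref{thm:main}. \qed

\end{document}
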